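\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm,fullpage,enumitem}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\1}{\mathbf{1}}
\newtheorem{proposition}{Proposition}
\newtheorem{corollary}{Corollary}
\newtheorem{lemma}{Lemma}
\newtheorem*{conditionQ}{Condition Q}
\theoremstyle{remark}
\newtheorem{remark}{Remark}
\newtheorem{example}{Example}

\title{\textbf{Delegating to an Electorate:\\ Optimal Bayesian Voting without Transfers}}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
A large group chooses a policy in $\R^d$. Preferences are smooth, independent and privately known, and there is no money. We find the limit of the highest total welfare gain attainable by any Bayesian incentive compatible mechanism, stochastic or not. The limit is reached by letting each voter pick a ballot from one convex set and averaging the ballots. The set solves a least-squares problem. Quadratic voting with a fixed budget is optimal exactly when the mean intensity of preferences does not depend on their direction. With quadratic loss, dominant-strategy mechanisms reach the Bayesian limit in one dimension and fall short of it in every higher dimension. With quadratic loss we also find the limit when policies are unbounded, in which case variance can serve as money.
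\end{abstract}

\section{Introduction}

\paragraph{Motivation.} A town sets budgets for schools, roads and parks. A committee sets a rate. The best policy depends on preferences that only the voters know, and payments cannot be used to elicit them. Which procedure maximizes total welfare?

With two alternatives, the answer is a qualified or weighted majority rule (Schmitz and Tr\"oger, 2012; Azrieli and Kim, 2014). With more, existing answers restrict either the incentives or the procedure. Gershkov, Moldovanu and Shi (2017) find the best deterministic dominant-strategy rule for finitely many ordered alternatives. They leave open what can be gained from Bayesian incentive compatibility. Rosar (2015) compares two Bayesian procedures for a continuous policy. Hylland and Zeckhauser (1979) propose what is now called quadratic voting with a fixed budget. To our knowledge, the best performance across \emph{all} Bayesian mechanisms for a continuous policy has not been determined, even for a large electorate with quadratic loss on a line.

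We solve this problem for large electorates, in any dimension and for general smooth preferences.

\paragraph{Main results.} We measure a mechanism by its total welfare gain over the best fixed policy. Let $v\in\R^d$ be a voter's marginal utility at that policy, in suitable units. Without incentive constraints the gain tends to $\E|v|^2$. For a compact convex set $K$, let $h_K(v)$ be the point of $K$ farthest in the direction $v$. Proposition \ref{p:main} shows that the highest gain under Bayesian incentive compatibility tends to
\[
\delta=\E|v|^2-\min_K\E|v-h_K(v)|^2 .
\]
The limit is attained by \emph{ballot averaging}: each voter picks a point of the minimizing $K$, and the policy is essentially the average of these points. In effect, each voter is delegated a $1/n$ share of the decision.

In one dimension, two ballots suffice (Corollary \ref{c:line}). In general, a centered ball is optimal if and only if $\E[\,|v|\mid v/|v|\,]$ is constant (Corollary \ref{c:qv}). Averaging over a ball is quadratic voting.

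Two further results concern quadratic loss. Proposition \ref{p:noise} removes the bound on policies. The planner can then charge each voter for influence by adding variance, and the limit is the value of a variational problem over convex functions. Proposition \ref{p:dic} compares incentive concepts. Dominant-strategy mechanisms attain $\delta$ when $d=1$. When $d\ge2$ they stay bounded away from it, for every prior with a continuous positive density on a convex domain.

All three propositions concern the limit as the electorate grows. We do not find the optimum for a fixed number of voters.

\paragraph{Contrast with earlier work on voting.} The closest paper is Rosar (2015). In one dimension, he shows that averaging reports from an optimally restricted set beats the median, for uniform priors and for a broader class when the committee is large. He allows interdependent values, which we do not. Averaging is also studied by Renault and Trannoy (2005), and Kawamura (2011) explains why binary messages are robust in large consultations. Carrasco and Fuchs (2009) treat two agents with quadratic loss, and Kim (2017) shows that cardinal Bayesian rules can beat ordinal ones with three or more alternatives. Our contribution is an upper bound over all mechanisms that matches what averaging achieves.

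Quadratic voting is efficient in large electorates when votes are bought with money (Lalley and Weyl, 2014). Its fixed-budget version is known to elicit the direction of a voter's preferences (Hylland and Zeckhauser, 1979; Benjamin et al., 2017; Braverman, 2021), and El-Mhamdi et al.\ (2023) prove a related approximate incentive property for the geometric median. We show when no other mechanism without money does better.

The spatial dominant-strategy literature centers on generalized and coordinatewise medians (Moulin, 1980; Kim and Roush, 1984; Gershkov, Moldovanu and Shi, 2019). Our separation in dimensions $d\ge2$ covers all stochastic mechanisms and assumes no continuity, anonymity or unanimity.

\paragraph{Applications.} Section \ref{s:app} treats a budget for several public goods and a committee that sets one number.

\paragraph{Methodology.} Our starting point is Kartik, Kleiner and Van Weelden (2021), henceforth KKV, who study one agent with quadratic loss. They split a lottery into its mean and variance, treat the variance as a nonnegative payment, and certify optimality among all lotteries with a multiplier on the nonnegativity constraint. Related uses of variance appear in Goltsman et al.\ (2009) and Kov\'a\v{c} and Mylovanov (2009), and the multiplier method builds on Amador and Bagwell (2013).

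With many voters, variance is a public bad, so the question is whether it can be billed to individuals. We show that it can when policies are unbounded and cannot when they are bounded. The second fact uses the entropy proof of Chang's inequality (Impagliazzo, Moore and Russell, 2014). It is in the spirit of the influence bounds of Al-Najjar and Smorodinsky (2000).

\paragraph{Outline.} Section \ref{s:model} sets up the model, and Section \ref{s:main} derives the optimal mechanisms. Section \ref{s:comp} compares them with dominant-strategy mechanisms. Sections \ref{s:app} and \ref{s:conc} give applications and open questions. Proofs are in the appendices.

\section{Model}\label{s:model}

\subsection{Collective Choice with Incomplete Information}

There are $n$ voters and a compact convex set of policies $A\subset\R^d$. Voter $i$ privately knows her type $\theta_i$. Types are drawn independently from a distribution $F$ on a measurable space $\Theta$. Her utility $u(a,\theta_i)$ is measurable in $\theta_i$ and twice continuously differentiable in $a$. We assume:
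\begin{enumerate}[label=(A\arabic*)]
\item The Hessians $a\mapsto\nabla^2u(a,\theta)$, $\theta\in\Theta$, are uniformly bounded and equicontinuous on $A$.
\item Utility and marginal utility are square integrable at each $a$. Expected utility $\E u(a,\theta)$ has a unique maximizer. It is interior to $A$, and the Hessian there is negative definite.
\item The marginal utility vector at that maximizer has a density on $\R^d$.
\end{enumerate}
Choose affine coordinates in which the maximizer is $0$ and the Hessian of expected utility there is $-2I$. Normalize $u(0,\theta)=0$ and write
\[
u(a,\theta)=2v(\theta)\cdot a-R(a,\theta),\qquad v(\theta):=\tfrac12\nabla u(0,\theta).
\]
Then $\E v=0$, and we set $\sigma^2:=\E|v|^2$. With $\bar R(a):=\E R(a,\theta)$, there are constants $c,C>0$ such that, on $A$,
\begin{equation}\label{e:R}
|R(a,\theta)|\le C|a|^2,\quad |\nabla R(a,\theta)|\le C|a|,\quad \bar R(a)\ge c|a|^2,\quad \bar R(a)=|a|^2+o(|a|^2).
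\end{equation}

Some results specialize to the standard spatial model, in which $\theta$ is an ideal point and loss is quadratic.

\begin{conditionQ}
$\Theta\subseteq\R^d$ is open and convex. $F$ has mean zero, finite variance, and a continuous positive density $f$ on $\Theta$. Utility is $u(a,\theta)=2\theta\cdot a-|a|^2$.
\end{conditionQ}

Under Condition Q, $0\in\Theta$, $v(\theta)=\theta$ and $R(a,\theta)=|a|^2$.

\subsection{The Planner's Problem}

A \emph{mechanism} measurably assigns a lottery over $A$ to each profile of reports. We write $\E[\,\cdot\mid\theta_i=\theta']$ for the expectation over the lottery and the other voters' types when $i$ reports $\theta'$. The mechanism is \emph{Bayesian incentive compatible} (BIC) if
\[
\E[u(a,\theta)\mid\theta_i=\theta]\ \ge\ \E[u(a,\theta)\mid\theta_i=\theta']\qquad\text{for all }i,\theta,\theta'.
\]
It is \emph{dominant-strategy incentive compatible} (DIC) if the same inequality holds conditional on every profile of the other reports. Its \emph{gain} is
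\[
W:=\E\sum_{i=1}^n u(a,\theta_i).
\]
Let $W_n^B$ and $W_n^D$ be the suprema of $W$ over BIC and DIC mechanisms. The constant policy $0$ shows that $W_n^B\ge W_n^D\ge0$.

\subsection{Discussion}

By the revelation principle, $W_n^B$ bounds the gain in every equilibrium of every procedure without transfers, including sequential ones. Utilities need not be concave, and types may have any dimension.

The gain is a total rather than an average. With independent types, the fixed policy $0$ is already nearly first best per capita. The total gain measures the value of consulting the voters, and it has a finite positive limit on which mechanisms differ.

\subsection{Preliminary Observations}

Applying a mechanism to a uniformly random permutation of the reports preserves BIC, DIC and the gain. So we may restrict attention to \emph{anonymous} mechanisms. For such a mechanism, define a voter's \emph{influence} by
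\[
h_n(\theta):=n\big(\E[a\mid\theta_1=\theta]-\E a\big).
\]

A \emph{ballot set} is a nonempty compact convex set $K\subset\R^d$. Its support function $H_K(x):=\max_{k\in K}x\cdot k$ is sublinear, meaning convex and positively homogeneous, and every finite sublinear function arises this way. For almost every $x$ the maximizer is unique and equals $h_K(x):=\nabla H_K(x)$. Let
\[
J(K):=\E\big[2v\cdot h_K(v)-|h_K(v)|^2\big]=\sigma^2-\E|v-h_K(v)|^2,\qquad \delta:=\sup_KJ(K).
\]

\begin{lemma}\label{l:ballot}
Some ballot set $K^*$ attains $\delta$, and $h^*:=h_{K^*}(v)$ is almost surely the same for all maximizers. Moreover, $\E h^*=0$ and $\E[v\cdot h^*]=\E|h^*|^2=\delta\ge(\E|v|)^2$.
\end{lemma}

\section{Ballots and Optimal Mechanisms}\label{s:main}

\subsection{Ballot Averaging}

Fix a closed ball around $0$ that lies in $A$ and has positive radius. Let $\tau$ be the projection onto it. Under \emph{ballot averaging} with ballot set $K$ and offset $e$, each voter picks $k_i\in K$ and the policy is
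\[
a=\tau\Big(\frac1n\sum_{i=1}^n(k_i-e)\Big).
\]
The projection only keeps the policy feasible, and it rarely binds when $n$ is large.

\begin{proposition}[Ballot averaging]\label{p:main}
$W_n^B\to\delta$, whereas the highest gain without incentive constraints tends to $\sigma^2$. Furthermore:
\begin{enumerate}[label=(\roman*)]
\item There are offsets $e_n\to0$ and symmetric Bayes--Nash equilibria of ballot averaging with ballot set $K^*$ whose gains tend to $\delta$.
\item Along any sequence of anonymous BIC mechanisms whose gains tend to $\delta$, the influence $h_n$ converges to $h^*$ in probability.
\end{enumerate}
\end{proposition}

A voter moves the expected policy by an amount of order $1/n$. The policy's variance is also of order $1/n$. So the planner could elicit the intensity of preferences if a more influential report raised that variance by a constant factor. But a bounded random variable whose mean is of order $1/n$ cannot respond so strongly to each of $n$ independent reports. Influence therefore has no price in the limit. Each voter takes the available influence that goes farthest in her preferred direction, and only the set of available influences remains to be designed.

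\subsection{Quadratic Voting}

The least-squares problem has an explicit solution in two leading cases.

\begin{corollary}\label{c:line}
If $d=1$, then $K^*=\big[\E[v\mid v<0],\,\E[v\mid v>0]\big]$ is optimal, and $\delta=(\E|v|)^2/(4p(1-p))$, where $p=\Pr(v>0)$.
\end{corollary}

Now let $K$ be the ball of radius $\rho$ centered at the origin. Each voter then has $\rho^2$ credits, and casting $k_j$ votes on issue $j$ costs $k_j^2$. This is quadratic voting with a fixed budget. Write $\omega:=v/|v|$.

\begin{corollary}[Quadratic voting]\label{c:qv}
A ball centered at the origin is an optimal ballot set if and only if $\E[\,|v|\mid\omega\,]$ is almost surely constant. In that case its radius is $\E|v|$ and $\delta=(\E|v|)^2$.
\end{corollary}

The condition holds when the law of $v$ is rotation invariant. For any prior, the ball of radius $\E|v|$ has $\sigma^2-J(K)=\operatorname{Var}|v|$, so quadratic voting loses little when intensities are concentrated.

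\subsection{Variance as Money}

Assume Condition Q, and now allow all policies in $\R^d$, requiring only that $\E|a|^2$ and each $\E[|a|^2\mid\theta_i=\theta]$ be finite. Let $W_n^\infty$ be the supremum of the gain over BIC mechanisms. For a convex function $H$ on $\Theta$ with $H(0)=0$ and $\nabla H\in L^2(F)$, let
\[
\mathcal J(H):=2\E H(\theta)-\E|\nabla H(\theta)|^2,\qquad \beta:=\sup_H\mathcal J(H).
\]
Since $H_K(\theta)=\theta\cdot h_K(\theta)$, we have $\mathcal J(H_K)=J(K)$. Hence $\beta\ge\delta$.

\begin{proposition}[Variance as money]\label{p:noise}
Under Condition Q, $W_n^\infty\to\beta$.
\end{proposition}

The mechanism that approaches $\beta$ averages the ballots $\nabla H(\theta_i)$ and adds noise. To first order, a voter's report raises the variance she expects by $2(\theta_i\cdot\nabla H(\theta_i)-H(\theta_i))/n$. This charge vanishes when $H$ is sublinear. The problem defining $\beta$ has the form of the screening problem of Rochet and Chon\'e (1998).

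\begin{corollary}\label{c:tails}
Assume Condition Q, and that $d=1$ or $F$ is rotation invariant. Then $\beta=\delta$ if and only if, for almost every direction $\omega$ and all $t>0$,
\begin{equation}\label{e:nbue}
\E[(|\theta|-t)^+\mid\omega]\le\E[\,|\theta|\mid\omega]\,\Pr(|\theta|>t\mid\omega).
\end{equation}
This holds if $f$ is logconcave.
\end{corollary}

So for rotation-invariant logconcave priors, quadratic voting is asymptotically optimal with no restriction on policies. With heavy tails, charging for influence pays, as it does in the money-burning auctions of Hartline and Roughgarden (2008). For example, if $d=1$ and $f(\theta)=\frac32(1+|\theta|)^{-4}$, then $\sigma^2=1$, $\delta=1/4$ and $\beta=1/3$.\footnote{Integration by parts gives $\mathcal J(H)=\E[2\psi H'-(H')^2]$ with $\psi(\theta)=\operatorname{sign}(\theta)(1+|\theta|)/3$. Since $\psi$ is increasing, $\beta=\E\psi^2=1/3$.}

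\begin{remark}\label{r:exp}
Any advantage of $\beta$ over $\delta$ requires exponentially large policies. Under Condition Q, the bound $\limsup W_n^B\le\delta$ still holds if $A$ is a ball whose radius $M_n\ge1$ satisfies $\log M_n=o(n)$.
\end{remark}

\subsection{Methodology}

The proofs turn on $S(\theta):=\E[|a|^2\mid\theta_1=\theta]$, which plays the role of an interim payment.

With unbounded policies, any nonnegative variance charge $t(\theta)$ can be imposed on all voters at once, by adding noise whose variance is proportional to $\prod_it(\theta_i)$. This extends KKV's substitution of noise for transfers to many agents. For the upper bound we put a multiplier $\ell(\theta)$ on the constraint that the charge be nonnegative. The resulting Lagrangian is quadratic in the policy and can be optimized profile by profile. We then concentrate $\ell$ near the type $0$, who pays least.

With bounded policies, an entropy inequality shows that $nS$ is asymptotically constant. The same holds for the nonlinear part of every type's utility, which is why Proposition \ref{p:main} does not need quadratic loss.

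\section{Comparisons}\label{s:comp}

With transfers and independent one-dimensional linear types, Bayesian and dominant-strategy incentives are equivalent (Gershkov et al., 2013). Without transfers, asymptotic equivalence depends on the dimension alone. We return to a fixed compact policy set $A$.

\begin{proposition}[Dominant strategies]\label{p:dic}
Assume Condition Q. If $d=1$, then $W_n^D\to\delta$. If $d\ge2$, then $\limsup_nW_n^D<\delta$.
\end{proposition}

In one dimension, a family of yes-or-no votes reaches the Bayesian limit. In higher dimensions, dominant strategies restrict how two voters' reports can jointly affect the policy's second moment. We show that this restriction is compatible with optimal averaging only if $K^*$ is a rectangular box, as in issue-by-issue voting. But a box is never optimal. It makes a voter who is nearly indifferent on an issue cast a full vote on it, and it is better to offer her a slightly larger vote on another issue in exchange for abstaining.

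\begin{example}
Let $F$ be standard normal on $\R^d$. Quadratic voting is asymptotically optimal, and the share of the first-best gain that it captures is
\[
\frac{\delta}{\sigma^2}=\frac{2\,\Gamma((d+1)/2)^2}{d\,\Gamma(d/2)^2}.
\]
The share is $2/\pi$, $\pi/4$ and $8/(3\pi)$ for $d=1,2,3$, and it tends to $1$ as $d$ grows. Suppose instead that each coordinate of some orthonormal basis is decided by a separate BIC mechanism. Applying the one-dimensional result to each coordinate caps the limiting share at $2/\pi$, whatever $d$ is.
\end{example}

\section{Applications}\label{s:app}

\paragraph{Public budgets.} Let $y_j$ be per capita spending on good $j$, and let utility be $\sum_j(\theta_j\log y_j-y_j)$. Suppose tastes are positive and bounded, with a density and mean $\mu$. Spending lies in a compact box in the open positive orthant that has $\mu$ in its interior. The best fixed budget is $\mu$. Our coordinates are $a_j=(y_j-\mu_j)/\sqrt{2\mu_j}$, so $v_j=(\theta_j-\mu_j)/\sqrt{2\mu_j}$. Consider quadratic voting in which a proposed change $\Delta_j$ in spending on good $j$ costs credits in proportion to $\Delta_j^2/\mu_j$. With the right budget, it is asymptotically optimal if and only if the mean length of $v$ does not depend on its direction. Otherwise the planner should reshape the ballot set.

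\paragraph{Setting one number.} By Corollary \ref{c:line}, a large committee needs only the ballots ``raise'' and ``lower.'' Their sizes should be inversely proportional to the expected numbers of voters who cast them, so a member of the expected minority moves the decision further. Finer ballots, deliberation and lotteries add nothing in the limit.

\section{Conclusion}\label{s:conc}

In a large electorate with independent preferences and bounded policies, the design of a mechanism without money reduces to the choice of one convex set. Several questions remain. We have not found the optimal mechanism for fixed $n$. For $d\ge2$ we have proved that dominant strategies fall short, but we have not computed by how much. Finitely many alternatives, boundary optima and correlated types lie outside our assumptions.

\section*{References}
{\small\begin{list}{}{\setlength{\leftmargin}{1.5em}\setlength{\itemindent}{-1.5em}\setlength{\itemsep}{0pt}\setlength{\parsep}{1pt}}
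\item Al-Najjar, N. and R. Smorodinsky (2000). Pivotal players and the characterization of influence. \emph{Journal of Economic Theory} 92.
\item Amador, M. and K. Bagwell (2013). The theory of optimal delegation with an application to tariff caps. \emph{Econometrica} 81.
\item Azrieli, Y. and S. Kim (2014). Pareto efficiency and weighted majority rules. \emph{International Economic Review} 55.
\item Benjamin, D., O. Heffetz, M. Kimball and D. Lougee (2017). The relationship between the normalized gradient addition mechanism and quadratic voting. \emph{Public Choice} 172.
\item Braverman, M. (2021). Optimization-friendly generic mechanisms without money. arXiv:2106.07752.
\item Carrasco, V. and W. Fuchs (2009). Dividing and discarding: A procedure for taking decisions with non-transferable utility. Working paper.
\item El-Mhamdi, E.-M., S. Farhadkhani, R. Guerraoui and L.-N. Hoang (2023). On the strategyproofness of the geometric median. \emph{AISTATS}.
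\item Gershkov, A., J. Goeree, A. Kushnir, B. Moldovanu and X. Shi (2013). On the equivalence of Bayesian and dominant strategy implementation. \emph{Econometrica} 81.
\item Gershkov, A., B. Moldovanu and X. Shi (2017). Optimal voting rules. \emph{Review of Economic Studies} 84.
\item Gershkov, A., B. Moldovanu and X. Shi (2019). Voting on multiple issues: What to put on the ballot? \emph{Theoretical Economics} 14.
\item Goltsman, M., J. H\"orner, G. Pavlov and F. Squintani (2009). Mediation, arbitration and negotiation. \emph{Journal of Economic Theory} 144.
\item Hartline, J. and T. Roughgarden (2008). Optimal mechanism design and money burning. \emph{STOC}.
\item Hylland, A. and R. Zeckhauser (1979). A mechanism for selecting public goods when preferences must be elicited. Kennedy School discussion paper, Harvard University.
\item Impagliazzo, R., C. Moore and A. Russell (2014). An entropic proof of Chang's inequality. \emph{SIAM Journal on Discrete Mathematics} 28.
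\item Kartik, N., A. Kleiner and R. Van Weelden (2021). Delegation in veto bargaining. \emph{American Economic Review} 111.
\item Kawamura, K. (2011). A model of public consultation: Why is binary communication so common? \emph{Economic Journal} 121.
\item Kim, K. H. and F. Roush (1984). Nonmanipulability in two dimensions. \emph{Mathematical Social Sciences} 8.
\item Kim, S. (2017). Ordinal versus cardinal voting rules: A mechanism design approach. \emph{Games and Economic Behavior} 104.
\item Kov\'a\v{c}, E. and T. Mylovanov (2009). Stochastic mechanisms in settings without monetary transfers: The regular case. \emph{Journal of Economic Theory} 144.
\item Lalley, S. and E. G. Weyl (2014). Nash equilibria for quadratic voting. arXiv:1409.0264.
\item Mas-Colell, A. (1984). On a theorem of Schmeidler. \emph{Journal of Mathematical Economics} 13.
\item Moulin, H. (1980). On strategy-proofness and single peakedness. \emph{Public Choice} 35.
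\item Renault, R. and A. Trannoy (2005). Protecting minorities through the average voting rule. \emph{Journal of Public Economic Theory} 7.
\item Rochet, J.-C. and P. Chon\'e (1998). Ironing, sweeping, and multidimensional screening. \emph{Econometrica} 66.
\item Rockafellar, R. T. (1970). \emph{Convex Analysis}. Princeton University Press.
\item Rosar, F. (2015). Continuous decisions by a committee: Median versus average mechanisms. \emph{Journal of Economic Theory} 159.
\item Schmitz, P. and T. Tr\"oger (2012). The (sub-)optimality of the majority rule. \emph{Games and Economic Behavior} 74.
\end{list}}

\newpage
\appendix
\numberwithin{equation}{section}
\numberwithin{lemma}{section}
{\Large\noindent\textbf{Appendices}}

\section{Proofs of Lemma \ref{l:ballot} and Proposition \ref{p:main}}

We write $\|\cdot\|$ for the $L^2(F)$ norm. Since $v$ has a density and mean zero, there is $c_0>0$ such that
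\begin{equation}\label{e:c0}
\E(v\cdot k)^+\ge c_0|k|\qquad\text{for all }k\in\R^d.
\end{equation}
We also use Blaschke's theorem: a uniformly bounded sequence of ballot sets has a subsequence that converges to a ballot set in the Hausdorff metric.

\begin{proof}[Proof of Lemma \ref{l:ballot}]
Along a maximizing sequence $K_j$, the norms $\|h_{K_j}(v)\|$ are bounded. For $k\in K_j$ we have $v\cdot k\le v\cdot h_{K_j}(v)$, so $c_0|k|\le\sigma\|h_{K_j}(v)\|$ by \eqref{e:c0}. Thus a subsequence converges to some $K^*$. Then $h_{K_j}\to h_{K^*}$ wherever the maximizer over $K^*$ is unique, and dominated convergence gives $J(K^*)=\delta$.

Uniqueness follows from $h_{(K+K')/2}=(h_K+h_{K'})/2$ and strict concavity of the objective in $h$. The first-order conditions for translating and scaling $K^*$ are $\E h^*=0$ and $\E[v\cdot h^*]=\E|h^*|^2$, and the latter then equals $\delta$. The centered ball of radius $\E|v|$ has $J=(\E|v|)^2$.
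\end{proof}

\subsection{Influence and Welfare}

Fix an anonymous mechanism, not necessarily BIC. Let $x_n:=n\E|a|^2$, and let $M\ge1$ bound $|a|$ on $A$.

\begin{lemma}\label{l:entropy}
If $g$ is measurable and $|g(a)|\le|a|^2$ on $A$, then
\[
n\,\E\big|\E[g(a)\mid\theta_1]-\E g(a)\big|\le9(1+x_n)\sqrt{\frac{\log(3nM^2)}{n}}.
\]
\end{lemma}

\begin{proof}
Assume $x_n>0$, as the claim is otherwise trivial. Write $g=(2|a|^2+g)-2|a|^2$, and let $G$ be either of these two functions. Then $0\le G\le3M^2$, and $\bar G:=\E G(a)$ lies in $[x_n/n,3x_n/n]$.

Let $Q$ be the law on $\Theta^n$ with density $\E[G(a)\mid\theta_1,\dots,\theta_n]/\bar G$ relative to $F^n$. Its relative entropy satisfies $D(Q\|F^n)\le\log(3nM^2/x_n)$. Since $F^n$ is a product, $D(Q\|F^n)\ge\sum_iD(Q_i\|F)$, where the marginals $Q_i$ are equal by anonymity. Pinsker's inequality gives
\[
\E\big|\E[G(a)\mid\theta_1]-\bar G\big|\le\bar G\sqrt{2D(Q_1\|F)}\le\frac{3x_n}{n}\sqrt{\frac{2\log(3nM^2/x_n)}{n}}.
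\]
Add the two bounds, and use $x^2\log(1/x)\le1\le\log(3nM^2)$ for $x>0$.
\end{proof}

Define
\[
\varepsilon_n(\theta'):=n\sup_{\theta\in\Theta}\big|\E[R(a,\theta)\mid\theta_1=\theta']-\E R(a,\theta)\big|,
\]
where $\theta$ is held fixed inside the expectations. Write $\bar v:=\frac1n\sum_iv(\theta_i)$.

\begin{lemma}\label{l:account}
The following hold for anonymous mechanisms.
\begin{enumerate}[label=(\alph*)]
\item $\|h_n\|^2\le x_n$, and $\E\varepsilon_n\le o(1)(1+x_n)$ with $o(1)$ independent of the mechanism. Also
\begin{equation}\label{e:account}
\big|W-2\E[v\cdot h_n]+n\E\bar R(a)\big|\le\E\varepsilon_n.
\end{equation}
\item Along a sequence with $W\ge0$, $x_n$ is bounded. If in addition $h_n\to h$ weakly in $L^2(F)$, then $\limsup W\le2\E[v\cdot h]-\|h\|^2$.
\item Suppose the pairs $(\theta_i,k_i)$ are i.i.d., with a law that may depend on $n$, and the $k_i$ are uniformly bounded with mean zero. If $a=\tau(\bar k)$, where $\bar k=\frac1n\sum_ik_i$, then $W=2\E[v(\theta_1)\cdot k_1]-\E|k_1|^2+o(1)$.
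\end{enumerate}
\end{lemma}

\begin{proof}
(a) The vectors $\E[a\mid\theta_i]-\E a$ are mutually orthogonal projections of $a$, so Bessel's inequality gives $\|h_n\|^2\le x_n$.

Fix $\eta>0$. By (A1), the Arzel\`a--Ascoli theorem and Taylor's formula, there are finitely many types $\theta^1,\dots,\theta^N$ such that each $R(\cdot,\theta)$ is within $\eta|a|^2$ of some $R(\cdot,\theta^j)$ throughout $A$. (Hence the supremum defining $\varepsilon_n$ can be taken over a countable set.) Applying Lemma \ref{l:entropy} to each $R(\cdot,\theta^j)/C$,
\[
\E\varepsilon_n\le9CN(1+x_n)\sqrt{\log(3nM^2)/n}+2\eta x_n .
\]
As $\eta$ is arbitrary, the bound on $\E\varepsilon_n$ follows.

Finally, anonymity and $\E v=0$ give $W=2\E[v\cdot h_n]-n\E R(a,\theta_1)$. Conditioning on $\theta_1$ shows that $n\E R(a,\theta_1)$ is within $\E\varepsilon_n$ of $n\E\bar R(a)$.

(b) By (a) and \eqref{e:R}, $0\le W\le2\sigma\sqrt{x_n}-cx_n+o(1)(1+x_n)$. So $x_n$ is bounded and $\E\varepsilon_n\to0$.

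For $r>0$, let $a^r:=a\1\{|a|\le r\}$, and define $h_n^r$ from $a^r$ as $h_n$ is defined from $a$. Each coordinate of $r(a-a^r)$ is at most $|a|^2$ in absolute value, so Lemma \ref{l:entropy} gives $\E|h_n-h_n^r|\to0$. By Bessel's inequality, $\|h_n^r\|^2\le n\E|a^r|^2\le x_n$. Hence $h_n^r\to h$ weakly, and $\liminf n\E|a^r|^2\ge\|h\|^2$. For any $\eta>0$, \eqref{e:R} gives an $r$ with $\bar R(a)\ge(1-\eta)|a^r|^2$ on $A$. Thus $\liminf n\E\bar R(a)\ge\|h\|^2$, and \eqref{e:account} completes the proof.

(c) Here $x_n\le\E|k_1|^2$ is bounded, so $W=2n\E[\bar v\cdot a]-n\E\bar R(a)+o(1)$ by (a). Since $\E|\bar k|^4=O(n^{-2})$, we have $n\E|a-\bar k|^2\to0$. Therefore $n\E[\bar v\cdot a]=\E[v(\theta_1)\cdot k_1]+o(1)$. For each $\eta>0$ there is $C_\eta$ with $|\bar R(a)-|a|^2|\le\eta|a|^2+C_\eta|a|^4$ on $A$. So $n\E\bar R(a)=\E|k_1|^2+o(1)$.
\end{proof}

Part (b) bounds the limiting gain of any sequence of mechanisms by $\max_h\{2\E[v\cdot h]-\|h\|^2\}=\sigma^2$. Part (c), applied to bounded mean-zero approximations of $v$, shows that this value is approached. This proves the claim in Proposition \ref{p:main} about the first best.

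\subsection{The Upper Bound}

Take any sequence of anonymous BIC mechanisms with $W\ge0$ and $n\to\infty$. By Lemma \ref{l:account}, $\|h_n\|$ is bounded and $\E\varepsilon_n\to0$. BIC implies
\begin{equation}\label{e:approxIC}
v(\theta)\cdot h_n(\theta)\ge v(\theta)\cdot h_n(\theta')-\tfrac12\big(\varepsilon_n(\theta)+\varepsilon_n(\theta')\big)\qquad\text{for all }\theta,\theta'.
\end{equation}
Choose $\eta_n\to0$ such that $G_n:=\{\theta:\varepsilon_n(\theta)\le\eta_n\}$ has $F(G_n)\to1$. Let $K_n$ be the closed convex hull of $h_n(G_n)$. By \eqref{e:approxIC},
\begin{equation}\label{e:support}
v(\theta)\cdot k\le v(\theta)\cdot h_n(\theta)+\tfrac12\big(\varepsilon_n(\theta)+\eta_n\big)\qquad\text{for all }\theta\text{ and all }k\in K_n.
\end{equation}
Taking positive parts and expectations, \eqref{e:c0} gives $c_0|k|\le\sigma\|h_n\|+o(1)$. So the sets $K_n$ are uniformly bounded for large $n$.

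Pass to a subsequence along which $K_n\to K$ and $\sum_n(1-F(G_n))<\infty$. Almost every $\theta$ lies in $G_n$ eventually. For such $\theta$, eventually $h_n(\theta)\in K_n$, and \eqref{e:support} gives $v(\theta)\cdot h_n(\theta)\ge H_{K_n}(v(\theta))-\eta_n$. So every limit point of $h_n(\theta)$ maximizes $v(\theta)\cdot k$ over $K$. By (A3) this maximizer is almost surely unique. Thus $h_n\to h_K(v)$ almost surely, and also weakly, since $\|h_n\|$ is bounded. Lemma \ref{l:account}(b) yields
\[
\limsup W\le J(K)\le\delta
\]
along the subsequence. Every subsequence has a further subsequence of this kind, so $\limsup W_n^B\le\delta$. If the gains tend to $\delta$, then each such $K$ is optimal and $h_K(v)=h^*$ by Lemma \ref{l:ballot}. This proves part (ii).

Under Condition Q, we may take $c=C=N=1$, and the size of $A$ enters the argument only through $\log(3nM^2)/n\to0$. This proves Remark \ref{r:exp}.

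\subsection{Attainment}

We use the following theorem of Mas-Colell (1984, Theorem 1). Let $X$ be a compact metric space, and let $\Delta(X)$ carry the weak topology. Take any Borel distribution over continuous payoff functions $g:X\times\Delta(X)\to\R$, with the supremum norm. Then there is a joint law of $(g,k)$ with that first marginal such that almost surely $k$ maximizes $g(\cdot,\pi)$, where $\pi$ is the law of $k$.

Let $X=K^*$. For $\pi\in\Delta(K^*)$ with mean $e$, define
\[
g_\theta(k,\pi):=\E\,u\Big(\tau\Big(\frac{k-e}{n}+z\Big),\theta\Big),\qquad z:=\frac1n\sum_{i=2}^n(k_i-e),
\]
where $k_2,\dots,k_n$ are drawn independently from $\pi$. This function is continuous in $(k,\pi)$. The theorem gives a symmetric, possibly mixed, equilibrium of ballot averaging whose offset $e_n$ equals the mean ballot. Assign a best response to any remaining null set of types. The associated direct mechanism is BIC.

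Compare two ballots $k,k'\in K^*$. The two policies differ by $O(1/n)$, because $\tau$ is $1$-Lipschitz. They differ by exactly $(k-k')/n$ outside an event of probability $O(1/n)$, because $\E|z|^2=O(1/n)$. By the gradient bound in \eqref{e:R}, the two values of $R$ differ by $O((|z|+1/n)/n)$. Hence, uniformly in $k,k'$ and $\pi$,
\[
n\big[g_\theta(k,\pi)-g_\theta(k',\pi)\big]=2v(\theta)\cdot(k-k')+O\big((1+|v(\theta)|)/\sqrt n\big).
\]
So for almost every type, all best responses converge to $h^*$. Ballots are bounded, so they converge in $L^2$, and $e_n\to\E h^*=0$. Lemma \ref{l:account}(c), applied to $k_i-e_n$, shows that the gain tends to $J(K^*)=\delta$. This proves part (i) and completes the proof of Proposition \ref{p:main}. \qed

\section{Proofs of Corollaries \ref{c:line} and \ref{c:qv}}

Every $h_K(v)$ is a function of $\omega$, and the best $L^2$ approximation of $v$ by a function of $\omega$ is $\E[v\mid\omega]=\E[\,|v|\mid\omega]\,\omega$. If $d=1$, this equals $h_K(v)$ for the interval in Corollary \ref{c:line}. The formula for $\delta$ then follows from $\E v^+=\E|v|/2$. If $\E[\,|v|\mid\omega]$ equals a constant $\rho$, it equals $h_K(v)$ for the centered ball of radius $\rho$, and $\delta=\rho^2$.

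Conversely, suppose the centered ball of radius $\rho$ is optimal. Then $\rho>0$, since $\delta>0$. Let $g$ be a smooth function on the unit sphere, extended to be positively homogeneous of degree one. For small $|\eta|$, the function $\rho|x|+\eta g(x)$ is sublinear. The first-order condition in $\eta$, together with Euler's identity $\omega\cdot\nabla g(\omega)=g(\omega)$, gives
\[
0=\E[(v-\rho\omega)\cdot\nabla g(\omega)]=\E[(|v|-\rho)g(\omega)].
\]
As $g$ is arbitrary, $\E[\,|v|\mid\omega]=\rho$. \qed

\section{Proofs of Proposition \ref{p:noise} and Corollary \ref{c:tails}}

\subsection{The Upper Bound}

Take anonymous BIC mechanisms with $W\ge0$, and let $S_n(\theta):=\E[|a|^2\mid\theta_1=\theta]$. Here $W=2\E[\theta\cdot h_n]-x_n$ and $\|h_n\|^2\le x_n$, so $\|h_n\|\le2\sigma$. Define
\[
q_n(\theta):=n\big(S_n(\theta)-S_n(0)\big),\qquad H_n(\theta):=\theta\cdot h_n(\theta)-\tfrac12q_n(\theta).
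\]
BIC says that $H_n(\theta)=\max_{\theta'}\{\theta\cdot h_n(\theta')-\frac12q_n(\theta')\}$. So $H_n$ is convex with subgradient $h_n$, $H_n(0)=0$, and
\begin{equation}\label{e:WH}
W=2\E H_n-nS_n(0).
\end{equation}

\emph{Step 1: compactness.} Monotonicity of subgradients gives $|h_n(y)|\ge|h_n(x)|/2$ whenever $y-x$ makes an angle of at most $60^\circ$ with $h_n(x)$. The set of such $y$ has $F$-probability bounded away from zero, uniformly over $x$ in a compact subset of $\Theta$. Since $\|h_n\|\le2\sigma$, the functions $h_n$ are uniformly bounded on compact sets.

Along a subsequence, then, $H_n$ converges locally uniformly to a convex $H$ with $H(0)=0$. Subgradients converge wherever the limit is differentiable (Rockafellar, 1970, Theorem 24.5). So $h_n\to\nabla H$ almost everywhere and weakly in $L^2(F)$. In particular, $\E\nabla H=0$.

We have $\theta\cdot h_n(0)\le H_n(\theta)\le\theta\cdot h_n(\theta)$, and both bounds are uniformly integrable. Hence $H_n\to H$ and $q_n\to q:=2(\theta\cdot\nabla H-H)$ in $L^1(F)$. Note that $q\ge0$ and that $q(\theta)=O(|\theta|)$ near $0$.

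\emph{Step 2: the multiplier.} Let $\ell$ be bounded, positive and bounded away from zero, with $\E\ell=1$. Let $m:\Theta\to\R^d$ be bounded with $\E m=0$. Put $L:=\frac1n\sum_i\ell(\theta_i)$ and $Z:=\frac1n\sum_im(\theta_i)$. For every profile and policy,
\[
L|a|^2\ge2a\cdot Z-|Z|^2/L.
\]
Taking expectations and multiplying by $n$,
\[
nS_n(0)+\E[\ell q_n]\ge2\E[m\cdot h_n]-n\E[|Z|^2/L].
\]
The last expectation term tends to $\|m\|^2$, because $n|Z|^2$ has mean $\|m\|^2$ and is bounded in $L^2$, while $1/L\to1$ boundedly in probability. Therefore
\[
\liminf nS_n(0)\ge2\E[m\cdot\nabla H]-\|m\|^2-\E[\ell q].
\]
Let $m\to\nabla H$ in $L^2(F)$. Take $\ell=\eta+(1-\eta)\1_B/F(B)$, where $B$ is the ball of radius $\eta$ around $0$. Then $\E[\ell q]\le\eta\E q+O(\eta)\to0$ as $\eta\to0$. So $\liminf nS_n(0)\ge\|\nabla H\|^2$, and \eqref{e:WH} gives $\limsup W\le\mathcal J(H)\le\beta$ along the subsequence. It follows that $\limsup W_n^\infty\le\beta$.

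\subsection{Attainment}

It suffices to approach $\mathcal J(H)$ for Lipschitz $H$. To see this, let $H^j$ be the supremum of the affine minorants of $H$ whose slopes have norm at most $j$. For large $j$, $H^j$ is Lipschitz and convex with $H^j(0)=0$, and $H^j\uparrow H$. Almost everywhere on $\{|\nabla H|\le j\}$ the two functions touch and have equal gradients. Elsewhere $|\nabla H^j|\le j<|\nabla H|$. Thus $\liminf\mathcal J(H^j)\ge\mathcal J(H)$.

So let $H$ be Lipschitz. Subtracting the linear function $\theta\cdot\E\nabla H$ weakly raises $\mathcal J$, so assume $\E\nabla H=0$. Let $h$ be a measurable selection of subgradients, and choose $b>\sup|h|$. Define
\[
q:=2(\theta\cdot h-H)\ge0,\qquad t(\theta):=\frac{q(\theta)}{n}+\frac{b^2-|h(\theta)|^2}{n^2}>0,\qquad\bar t:=\E t.
\]
Let the policy be $\frac1n\sum_ih(\theta_i)$ plus mean-zero noise whose expected squared norm, given the profile, is $\bar t^{\,1-n}\prod_it(\theta_i)$.

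A voter who reports $\theta'$ faces the mean policy $h(\theta')/n$ and expected squared noise $t(\theta')$. The policy's second moment is then $q(\theta')/n$ plus a constant. Up to a constant, her utility is
\[
\frac2n\big[H(\theta')+(\theta-\theta')\cdot h(\theta')\big],
\]
which convexity makes largest at $\theta'=\theta$. So the mechanism is BIC. Its gain is $2\E[\theta\cdot h]-\|h\|^2-n\bar t=\mathcal J(H)-O(1/n)$. \qed

\subsection{Proof of Corollary \ref{c:tails}}

Let $\rho(\omega):=\E[\,|\theta|\mid\omega]$. By Corollaries \ref{c:line} and \ref{c:qv}, $\delta=\E\rho(\omega)^2$, attained by $H^*(\theta)=\rho(\omega)|\theta|$.

Suppose \eqref{e:nbue} holds. Given an admissible $H$, let $b_\omega(r)$ be the right derivative of $r\mapsto H(r\omega)$. It is increasing, and
\[
H(r\omega)=b_\omega(0)r+\int_{(0,\infty)}(r-t)^+\,\mathrm db_\omega(t).
\]
So \eqref{e:nbue} gives $\E[H\mid\omega]\le\rho(\omega)\E[b_\omega(|\theta|)\mid\omega]$. Also $|\nabla H|\ge|b_\omega(|\theta|)|$ almost everywhere. Hence $\mathcal J(H)\le\E[2\rho b-b^2]\le\E\rho^2=\delta$.

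Suppose \eqref{e:nbue} fails at $t$. Add $\eta(|\theta|-t)^+$ to $H^*$, on the relevant half-line only if $d=1$. The result is convex. Conditional on each affected direction, $\mathcal J$ changes by
\[
2\eta\big(\E[(|\theta|-t)^+\mid\omega]-\rho(\omega)\Pr(|\theta|>t\mid\omega)\big)-O(\eta^2),
\]
which is positive for small $\eta>0$.

If $f$ is logconcave, so is the conditional density of $|\theta|$, which is proportional to $r^{d-1}f(r\omega)$. Its mean residual life is then decreasing, which gives \eqref{e:nbue}. \qed

\section{Proof of Proposition \ref{p:dic}}

Let $\alpha$ and $s$ denote the expectations of $a$ and $|a|^2$ given the whole profile. Voter $i$'s utility is $2\theta_i\cdot\alpha-s$. Every DIC mechanism is BIC, so $\limsup W_n^D\le\delta$.

\subsection{One Dimension}

Choose $r>0$ with $[-3r,3r]\subset A\cap\Theta$. For $|t|<r$, let
\[
X_t:=\frac1n\sum_i\E\big[\theta_i\mid\1\{\theta_i>t\}\big],\qquad p_t:=\1\{X_t>t\}.
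\]
Define
\[
\alpha:=-r+\int_{-r}^rp_t\,\mathrm dt,\qquad s:=r^2+2\int_{-r}^rt\,p_t\,\mathrm dt.
\]
Given $\int p_t\,\mathrm dt$, the second integral is smallest when $p_t$ is the indicator of an initial interval. Hence $\alpha^2\le s\le2r^2$, and the equal lottery over $\alpha\pm\sqrt{s-\alpha^2}$ lies in $A$ and has these moments.

Up to a term that she cannot affect, voter $i$'s utility is $2\int(\theta_i-t)p_t\,\mathrm dt$. Her report affects $p_t$ only through whether it exceeds $t$, and exceeding $t$ weakly raises $p_t$. So the mechanism is DIC. Substituting $t=z/\sqrt n$, its gain is
\[
2n\int_{-r}^r\big[\E(X_t-t)^+-(-t)^+\big]\mathrm dt=2\int_{|z|<r\sqrt n}\big[\E(\sqrt nX_{z/\sqrt n}-z)^+-(-z)^+\big]\mathrm dz.
\]
The integrand is nonnegative by Jensen's inequality. For fixed $z$, the variable $\sqrt nX_{z/\sqrt n}$ is a normalized sum of bounded i.i.d.\ mean-zero terms whose variance tends to $\delta$, by Corollary \ref{c:line}. So it converges in law to $Y\sim N(0,\delta)$. By Fatou's lemma, the lower limit of the gain is at least
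\[
2\int_\R\big[\E(Y-z)^+-(-z)^+\big]\mathrm dz=\E Y^2=\delta.
\]

\subsection{Higher Dimensions}

Let $d\ge2$. Suppose, for a contradiction, that some sequence of anonymous DIC mechanisms with $n\to\infty$ has $W\to\delta$. Write $H:=H_{K^*}$, $h:=\nabla H$ and $Z:=\frac1n\sum_ih(\theta_i)$.

\medskip\emph{Step 1: the policy is close to the average ballot.} By Proposition \ref{p:main}(ii) and boundedness in $L^2$, $h_n\to h$ weakly. Lemma \ref{l:ballot} then gives $x_n=2\E[\theta\cdot h_n]-W\to\delta$, and
\[
n\E|a-Z|^2=x_n-2\E[h_n\cdot h]+\|h\|^2\to0.
\]
By the Cauchy--Schwarz inequality,
\begin{equation}\label{e:L1}
\E\big|ns-n|Z|^2\big|\to0.
\end{equation}

\emph{Step 2: a restriction implied by dominant strategies.} Fix all reports except two, $x$ and $x'$. Let $\partial_j$ and $\partial'_j$ denote distributional derivatives in their coordinates on $\Theta\times\Theta$. DIC makes $2x\cdot\alpha-s$ convex in $x$ with gradient $2\alpha$ almost everywhere, and likewise for $x'$. Therefore
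\[
\partial_j\alpha_p=\partial_p\alpha_j,\qquad\partial_js=2\sum_px_p\,\partial_j\alpha_p,\qquad\partial'_ls=2\sum_px'_p\,\partial'_l\alpha_p.
\]
Computing $\partial_j\partial'_ls$ in both ways gives $\sum_p(x_p-x'_p)\partial_j\partial'_l\alpha_p=0$ for all $j,l$. By the symmetry in $j$ and $p$, also $\sum_j(x_j-x'_j)\partial_j\partial'_l\alpha_p=0$ for all $p,l$. Multiplying by $2x_p$ and summing over $p$,
\begin{equation}\label{e:pde}
\sum_j(x_j-x'_j)\,\partial_j\partial'_ls=0.
\end{equation}

Fix $l$ and test functions $\phi,\psi\in C_c^\infty(\Theta)$, and define
\[
\kappa(x,x'):=\frac{\operatorname{div}(x\phi)(x)\,\partial_l\psi(x')-\sum_j\partial_j\phi(x)\,\partial_l(x_j\psi)(x')}{f(x)f(x')}.
\]
Testing \eqref{e:pde} against $\phi(x)\psi(x')$ shows that, for any two voters $i\ne i'$,
\begin{equation}\label{e:orth}
\E\big[\kappa(\theta_i,\theta_{i'})\,s\mid\text{all other types}\big]=0.
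\end{equation}
We can write $\kappa(x,x')=\sum_{j=0}^dg_j(x)\tilde g_j(x')$, where each $g_j$ and $\tilde g_j$ is a derivative of a test function divided by $f$. So these functions are bounded and have mean zero under $F$.

\medskip\emph{Step 3: the restriction passes to the limit.} Let $\gamma$ be the vector of all the $g_j$ and $\tilde g_j$, and let $\xi:=n^{-1/2}\sum_i\gamma(\theta_i)$, with components $\xi_j$ and $\tilde\xi_j$. Let $\xi^{ii'}$ be the same sum with the terms $i$ and $i'$ omitted. Fix a smooth, compactly supported $\chi\ge0$ with $\chi(0)>0$, and put
\[
T_n:=\frac1n\sum_{i\ne i'}\kappa(\theta_i,\theta_{i'})\,\chi(\xi^{ii'}).
\]
By \eqref{e:orth}, $\E[T_ns]=0$.

We claim that $T_n$ is bounded uniformly in $n$ and the profile. Expand $\chi(\xi^{ii'})$ around $\xi$ to first order. The remainders are $O(1/n)$ each, so they contribute $O(1)$ in total. Adding the diagonal terms $i=i'$ also contributes $O(1)$. Hence
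\[
T_n=\chi(\xi)\sum_j\xi_j\tilde\xi_j-\nabla\chi(\xi)\cdot\sum_j\Big(\frac{\tilde\xi_j}{n}\sum_ig_j(\theta_i)\gamma(\theta_i)+\frac{\xi_j}{n}\sum_i\tilde g_j(\theta_i)\gamma(\theta_i)\Big)+O(1).
\]
This is bounded because $\chi$ has compact support.

Now \eqref{e:L1} implies $\E[T_n\,n|Z|^2]\to0$. We can also compute this expectation directly. Since $\kappa$ has mean zero in each argument, the only term of $|Z|^2$ that survives multiplication by $\kappa(\theta_1,\theta_2)\chi(\xi^{12})$ is $2h(\theta_1)\cdot h(\theta_2)/n^2$. So
\[
\E[T_n\,n|Z|^2]=\frac{2(n-1)}{n}\,\E\big[\kappa(\theta_1,\theta_2)\,h(\theta_1)\cdot h(\theta_2)\big]\,\E\chi(\xi^{12}).
\]
By the central limit theorem, $\E\chi(\xi^{12})$ has a positive limit. We conclude that
\begin{equation}\label{e:limit}
\E\big[\kappa(\theta_1,\theta_2)\,h(\theta_1)\cdot h(\theta_2)\big]=0\qquad\text{for all }l,\phi,\psi.
\end{equation}

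\emph{Step 4: the ballot set is a box.} Since $h$ is homogeneous of degree zero, $\int h\operatorname{div}(x\phi)\,\mathrm dx=0$. Let $N_\phi:=\int H\,\nabla^2\phi\,\mathrm dx$. This matrix is symmetric, with entries $-\int h_p\,\partial_j\phi\,\mathrm dx$. As $\psi$ is arbitrary, \eqref{e:limit} says that
\[
\sum_p(N_\phi x)_p\,\partial_lh_p=0\qquad\text{on }\Theta,\text{ for every }l.
\]
Therefore $\nabla(N_\phi x\cdot h)=N_\phi h$. So $N_\phi h$ is a gradient, and its Jacobian $N_\phi\nabla^2H$ is symmetric. Testing this against $\psi$ gives $N_\phi N_\psi=N_\psi N_\phi$.

Commuting symmetric matrices are diagonal in a common orthonormal basis. In that basis, all mixed second derivatives of $H$ vanish on $\Theta$. So $H$ is additively separable on a cube around $0$, and hence everywhere by homogeneity:
\[
H(x)=\sum_jH_j(x_j),\qquad H_j(z)=b_jz^++c_j(-z)^+ .
\]
Among such functions, the least-squares problem separates by coordinate. Optimality thus forces $b_j=\E[\theta_j\mid\theta_j>0]>0$ and $c_j=-\E[\theta_j\mid\theta_j<0]>0$, where $\theta_j$ now denotes a coordinate.

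\medskip\emph{Step 5: a box is not optimal.} Choose $\eta>0$ with $(b_2+\eta)^2<b_2^2+\min\{b_1,c_1\}^2$, and let
\[
\hat H(x):=\max\big\{H_1(x_1)+H_2(x_2),\ (b_2+\eta)x_2\big\}+\sum_{j\ge3}H_j(x_j).
\]
This function is sublinear, and $\hat H\ge H$. It exceeds $H$ exactly on the open cone $\{x:\eta x_2>H_1(x_1)\}$, which has positive probability because $0\in\Theta$. Almost everywhere on that cone,
\[
|\nabla\hat H|^2-|\nabla H|^2=(b_2+\eta)^2-b_2^2-H_1'(x_1)^2<0.
\]
Off the cone, the gradients agree almost everywhere. Hence $\mathcal J(\hat H)>\mathcal J(H)=\delta$, which contradicts the definition of $\delta$. \qed

\end{document}
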